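\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Cdb}{{\mathbb C}}
\newcommand{\Kdb}{{\mathbb K}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}

\begin{document}
\title[The lattice of hereditary subalgebras]{The lattice of hereditary
subalgebras of a $C^*$-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hereditary subalgebras of a $C^*$-algebra are its noncommutative open
sets. We prove that this topology determines the algebra: two separable
$C^*$-algebras have isomorphic lattices of hereditary subalgebras
(equivalently, of closed left ideals) if and only if they are Jordan
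$*$-isomorphic. Only the ordering by inclusion is used. In particular, the
lattice determines a separable simple $C^*$-algebra up to isomorphism or
anti-isomorphism. The theorem also holds for $\sigma$-unital algebras with no
$2$-homogeneous ideal, and it fails for general $C^*$-algebras. Finally, we
describe all lattice isomorphisms for a large class of unital algebras, and
give an application to $C^*$-modules and Morita equivalence.
\end{abstract}

\thanks{MSC (2020) Primary 46L05, 46L85, Secondary 06B05, 46H10, 46H40, 46L08.}

\maketitle

\section{INTRODUCTION}

Blecher, Hay and Neal showed in \cite{BHN} that in any operator algebra the
hereditary subalgebras, the one-sided ideals with a suitable approximate
identity, and the open projections are different descriptions of a single
lattice. Their work treats this lattice as the topology of a noncommutative
space, a point of view due to Akemann \cite{Ake,Ake2}. Here we take up the
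most basic question that this point of view raises: does the topology
determine the algebra? For nonselfadjoint algebras it cannot, since $\Cdb$ and
the algebra spanned by $1$ and a nonzero square-zero matrix each have just two
hereditary subalgebras. For commutative $C^*$-algebras it does, because a
locally compact Hausdorff space can be rebuilt from its lattice of open sets.
We shall prove that it does for all separable $C^*$-algebras.

Write $\cH(A)$ for the set of hereditary subalgebras ({\em HSA's}) of a
$C^*$-algebra $A$, ordered by inclusion. It is isomorphic to the lattice of
closed left ideals of $A$, and to the lattice of closed faces of the cone
$A_+$ (see \cite[Section 1.5]{Ped}). A Jordan $*$-isomorphism $A \to B$
carries $A_+$ onto $B_+$, and so induces an isomorphism
$\cH(A) \cong \cH(B)$. Thus the Jordan structure is the most that one can hope
to recover. Our main result, Theorem \ref{main}, says that one can recover it:
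{\em separable $C^*$-algebras $A$ and $B$ are Jordan $*$-isomorphic if and
only if $\cH(A) \cong \cH(B)$.} The difficulty is that a lattice isomorphism
need not respect orthogonality, and need not be linear in any sense. Right
multiplication by an invertible element permutes the closed left ideals of a
unital algebra. Every field automorphism of $\Cdb$ acts on $\cH(M_n)$, and
every homeomorphism of the $2$-sphere acts on $\cH(C([0,1],M_2))$.

The paper is arranged as follows. In Section 2 we see that a lattice
isomorphism acts by a semilinear map in each irreducible representation of
dimension at least three. In Section 3 we show that these maps are continuous
and locally uniformly bounded, with harmless exceptions. In Section 4 we
replace them by unitaries and antiunitaries which implement a Jordan
$*$-isomorphism. Section 5 deals with two-dimensional representations, where
projective geometry gives no information and we use the topology of the sphere
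instead. In Section 6 we give applications, and an example showing that some
countability hypothesis is necessary.

Earlier reconstruction theorems use more than the order. Akemann \cite{Ake2}
and Giles and Kummer \cite{GK} recover a $C^*$-algebra from its open
projections together with their position in a von Neumann algebra. Shultz
\cite{Sh} uses the pure states with their transition probabilities,
orientation and uniform structure. Kruml and Resende \cite{KR} use the
quantale of all closed subspaces. The quantale of closed one-sided ideals was
studied in \cite{BRV}, and Akemann and Bice \cite{AB} showed that the bare
lattice $\cH(A)$ detects many features of $A$, including its ideals. As far as
we know, it was not known whether the order alone determines the algebra, even
for simple unital algebras. The closest results of our type are the theorem of
Kakutani and Mackey on the lattice of closed subspaces of Hilbert space
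\cite{KM} (see also \cite{FL}), which concerns the compact operators, and
Mori's theorem on projection lattices of von Neumann algebras \cite{Mori}. The
gliding hump arguments in Section 3 are in the tradition of \cite{KM,Kap}. In
Section 4 we use ideas of Gardner \cite{Gar}, of Brown \cite{Br}, and of
Blecher, Muhly and Paulsen \cite{BMP}.

Some notation: $A^1$ is the unitization of $A$, and $A_{sa}$ is its
selfadjoint part. For each $t$ in the spectrum $\hat{A}$ we fix an irreducible
representation $a \mapsto a_t$ in that class, on a Hilbert space $H_t$, and we
write $a\xi$ for $a_t \xi$. The function $\dim H_t$ is lower semicontinuous,
and finite dimensional points of $\hat{A}$ are closed. If $C \subset \hat{A}$
is closed, then $A_C$ is the quotient with spectrum $C$. By {\em transitivity}
we mean Kadison's theorem \cite[2.8.2, 2.8.3]{Dix}: given contractions $x_t$
on $H_t$ and finite dimensional subspaces $E_t \subset H_t$, for finitely many
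$t$, there is an $a \in A$ with $\Vert a \Vert \leq 2$ which agrees with each
$x_t$ on $E_t$, and which is selfadjoint if the $x_t$ are.

A {\em field} is a family $V = (V_t)$ of closed subspaces $V_t \subset H_t$,
and $L(V)$ is the left ideal of elements of $A$ annihilating every $V_t$. A
{\em line} is a one-dimensional subspace of some $H_t$, regarded as a field.
The {\em null field} of a subset of $A^1$ consists of the vectors which it
annihilates. Null fields will be called {\em closed}; they are the atomic
parts of Akemann's closed projections. If $L$ is a closed left ideal with null
field $V$, then
\begin{equation} \label{dist}
\dist(a,L) = \sup \{ \Vert a \xi \Vert : t \in \hat{A}, \ \xi \in V_t, \
\Vert \xi \Vert \leq 1 \}, \qquad a \in A .
\end{equation}
Indeed $\dist(a,L)^2$ is the maximum of $\omega(a^*a)$ over the weak* closed
face of quasistates vanishing on $L$, and this is attained at an extreme
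point. Hence $V \mapsto L(V)$ is an order reversing bijection from the closed
fields onto the closed left ideals. If $V$ is closed and $g \in A^1$ is
invertible, then $gV$ is closed. If $a \in A_{sa}$ and $I \subset {\mathbb R}$
is closed, then the spectral subspaces of the $a_t$ for $I$ form a closed
field $V(a,I)$. A product $XY$ of sets of operators means the closed real span
of the products.

\section{LATTICE ISOMORPHISMS AND COLLINEATIONS}

In Sections 2--5, $A$ and $B$ are $\sigma$-unital $C^*$-algebras with strictly
positive contractions $k_A$ and $k_B$, and $\Phi$ is an order isomorphism from
the closed fields of $A$ onto those of $B$. The irreducible representations of
$B$ act on spaces $K_t$.

\begin{lemma} \label{col}
The map $\Phi$ restricts to a bijection $\varphi$ between lines. There is a
homeomorphism $\hat{A} \to \hat{B}$, by which we identify both spaces with a
single space $T$, such that $\varphi$ restricts to a bijection $\varphi_t$
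from the lines in $H_t$ onto the lines in $K_t$. If either of these spaces is
finite dimensional, their dimensions agree. If $\dim H_t \geq 3$, then
$\varphi_t$ is induced by a semilinear bijection $S_t : H_t \to K_t$.
\end{lemma}

\begin{proof}
By transitivity, the field spanned by finitely many lines is closed. So the
lines are the atoms of the lattice. The join of two distinct lines contains a
third exactly when they lie in the same $H_t$, and it is then their span. This
gives a bijection $\hat{A} \to \hat{B}$ and collineations $\varphi_t$, to
which the fundamental theorem of projective geometry \cite[Chapter III]{Baer}
applies. Finally, $C \subset \hat{A}$ is closed iff the field which is $H_t$
for $t \in C$, and $0$ elsewhere, is closed.
\end{proof}

Note that $\ell \subset V$ iff $\varphi(\ell) \subset \Phi(V)$, and that
$\Phi$ restricts to the quotients $A_C$ and $B_C$. We call $t$ {\em
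semilinear} if $\dim H_t \geq 2$ and $\varphi_t$ is induced by a semilinear
bijection $S_t$. Then $S_t$ is unique up to a scalar. If it is continuous,
then it is linear or conjugate linear, and we put
$\kappa(t) = \Vert S_t \Vert \Vert S_t^{-1} \Vert$. If $\dim H_t = 1$ we let
$S_t$ be any unitary and put $\kappa(t) = 1$. In all other cases
$\kappa(t) = \infty$. We often drop the subscript from $S_t$.

For a sequence of lines $(\ell_n)$, let $\Lim \ell_n$ be the intersection over
$N$ of the closed fields generated by $\{ \ell_n : n \geq N \}$. This is the
null field of $\bigcup_N L_N$, where $L_N = \bigcap_{n \geq N} L(\ell_n)$.
Clearly $\Phi(\Lim \ell_n) = \Lim \varphi(\ell_n)$. We call a closed field $V$
{\em tight} if $k_A$ is bounded below on $V$, uniformly in $t$. Since
$Ak_A = A$, it is equivalent that some element of $A$ be bounded below on $V$.

\begin{lemma} \label{esc}
For each $\epsilon > 0$ there is a $\delta > 0$ such that if $\xi, \eta$ are
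unit vectors with $\varphi(\Cdb \xi) = \Cdb \eta$ and
$\Vert k_A \xi \Vert < \delta$, then $\Vert k_B \eta \Vert < \epsilon$. The
same holds for $\varphi^{-1}$. In particular, $V$ is tight iff $\Phi(V)$ is
tight.
\end{lemma}

\begin{proof}
Otherwise there are corresponding unit vectors $\xi_n \in H_{t_n}$ and
$\eta_n$, with $k_A \xi_n \to 0$ and $\Vert k_B \eta_n \Vert \geq \epsilon$.
Any weak* cluster point of the states given by the $\eta_n$ is nonzero, and
vanishes on the left ideals defining $\Lim \Cdb \eta_n$. So this field is
nonzero, and the same is true for any subsequence. We shall find a subsequence
with $\Lim \Cdb \xi_n = 0$, which is a contradiction.

As $k_A$ is injective on each $H_t$, we may pass to a subsequence for which
$\Vert k_A \xi_n \Vert \leq 2^{-n}$, and $\xi_n$ is within $8^{-n}$ of the
spectral subspace of $k_A$ for $I_n$, where the $I_n \subset (0,1]$ are
disjoint compact intervals tending to $0$. Choose contractions
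$d_m = f_m(k_A) \in A$, where $f_m$ is $1$ on $I_m$ and $0$ on the other
intervals. Then $\Vert d_n \xi_n \Vert \geq 7/8$, and
$\Vert d_m \xi_n \Vert \leq 8^{-n}$ for $m \neq n$. Suppose that
$\zeta_n \in H_{t_n}$ and $s = \sum \Vert \zeta_n \Vert < \infty$. By
transitivity there are $c_m \in A$ with $c_m d_m \xi_m = \zeta_m$ and
$\Vert c_m \Vert \leq 3 \Vert \zeta_m \Vert$. Then $x = \sum c_m d_m$ has norm
at most $3s$, and $\sum \Vert x \xi_n - \zeta_n \Vert \leq 3s/7$. Iterating,
we get an $x \in A$ with $\Vert x \Vert \leq 6s$ and $x \xi_n = \zeta_n$ for
all $n$. Taking $\zeta_n = a k_A \xi_n$ for $n \geq N$, and $0$ otherwise,
shows that $\dist(a k_A, L_N) \leq 6 \Vert a \Vert 2^{1-N}$. So
$\bigcup L_N$ is dense in $A$, as required.
\end{proof}

\begin{lemma} \label{angle}
Let $V, W$ be closed fields with $V \cap W = 0$ and $V$ tight. Then there is
an $x \in A_+$ with $xW = 0$ and $\Vert x \xi \Vert \geq \Vert \xi \Vert$ for
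$\xi$ in $V$. Hence there is a constant $c$ with
$\Vert \xi \Vert + \Vert \zeta \Vert \leq c \Vert \xi + \zeta \Vert$ for all
$t \in T$, $\xi \in V_t$ and $\zeta \in W_t$.
\end{lemma}

\begin{proof}
The left ideal $L(V) + L(W)$ has null field $0$, so it is dense. Take
$a \in A$ bounded below by $2$ on $V$, and $l \in L(V)$, $l' \in L(W)$ with
$\Vert a - l - l' \Vert < 1$. Then $x = |l'|$ works. For the last assertion,
$\Vert \xi \Vert \leq \Vert x (\xi + \zeta) \Vert$.
\end{proof}

\section{AUTOMATIC CONTINUITY}

\begin{lemma} \label{inf}
If $H_t$ is infinite dimensional, then $\kappa(t) < \infty$.
\end{lemma}

\begin{proof}
An additive map with closed graph is real linear, and so continuous. Thus if
$S = S_t$ is discontinuous, there are $\rho_m \to 0$ and a unit vector $\xi$
such that $S \rho_m$ converges to a nonzero multiple of $S\xi$. Replacing
$\xi$ by a multiple, we may assume that $S \rho_m \to S \xi \neq 0$.

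There is a closed field $W$ with $W_t$ infinite dimensional and
$\xi \notin W_t$. Indeed, choose a nonzero $\xi' \perp \xi$ and
$a \in A_{sa}$ with $a \xi = \xi$ and $a \xi' = -\xi'$. One of
$V(a,(-\infty,0])$ and $V(a,[0,\infty))$ is infinite dimensional at $t$. The
first omits $\xi$. The second omits $\xi'$, and can be moved by a unitary in
$A^1$ so as to omit $\xi$.

Choose linearly independent $\zeta_n \in W_t$. We construct $y_n \in A$, with
$\Vert y_n \Vert \leq 2^{-n-1}$, annihilating
$\xi, \zeta_1, \dots, \zeta_{n-1}$. Let $g_n = 1 + y_1 + \cdots + y_n$. Given
$g_{n-1}$, choose a positive integer $M$ with
$\Vert S g_{n-1} \zeta_n \Vert < M/n$. For $m$ large we have
$\Vert S \rho_m - S \xi \Vert < 1/n$, and by transitivity we can arrange that
$y_n \zeta_n = M \rho_m$. Then $g = \lim g_n$ is invertible, $g \xi = \xi$,
and $\Vert M^{-1} S g \zeta_n - S \xi \Vert < 2/n$. So $S\xi$ lies in the
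closed subspace $\Phi(gW)_t = S g W_t$. Hence $\xi = g^{-1} \xi \in W_t$, a
contradiction.
\end{proof}

For $a \in A_{sa}$ and $\epsilon > 0$, let $\Omega(a,\epsilon)$ be the set of
$t$ for which the spectrum of $a_t$ has diameter greater than $\epsilon$.
These sets are open, and they cover $\{ t : \dim H_t \geq 2 \}$.

\begin{proposition} \label{bdd}
The function $\kappa$ is bounded on the set of semilinear points of
$\Omega(a,\epsilon)$, apart from finitely many finite dimensional points.
\end{proposition}

\begin{proof}
All points $t$ in this proof are semilinear. We begin with a claim. Suppose
that $V$ and $R$ are closed fields, one of them tight, with $V \cap R = 0$,
and that $e \in A^1$ is a contraction with $e H_t \subset R_t$ for all $t$.
Then there is a constant $c$ such that, for all but finitely many $t$,
\begin{equation} \label{claim}
\Vert S e \rho \Vert \leq c \Vert S \xi \Vert
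\qquad (\rho \in H_t, \ \xi \in V_t, \ \Vert \rho \Vert \leq 1 = \Vert \xi \Vert).
\end{equation}

Let $y \in A$ with $\Vert y \Vert < 1$. The closed field $G = (1 + ey) V$
satisfies $G \cap R = 0$, and it is tight if $V$ is. By Lemma \ref{esc}, Lemma
\ref{angle} applies to $\Phi(G)$ and $\Phi(R)$. Since
$S \xi = S(1+ey)\xi - S e y \xi$, we get a constant $c_y$ with
\begin{equation} \label{cy}
\Vert S e y \xi \Vert \leq c_y \Vert S \xi \Vert \qquad
\text{for all } t \text{ and all } \xi \in V_t .
\end{equation}
Suppose that the claim fails. Since $S$ is additive, there are distinct $t_n$,
unit vectors $\xi_n \in V_{t_n}$, and $\rho_n \in H_{t_n}$, with
$\Vert \rho_n \Vert \leq 2^{-n-3}$ and
$\Vert S e \rho_n \Vert \geq n \Vert S \xi_n \Vert$. Inductively choose
$y_n \in A$ with $\Vert y_n \Vert \leq 2^{-n-2}$, with $y_n \xi_m = 0$ for
$m < n$, and with $y_n \xi_n = \pm \rho_n$. One of the two signs gives
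$\Vert S e (y_1 + \cdots + y_n) \xi_n \Vert \geq \Vert S e \rho_n \Vert$, and
we use that one. Then $y = \sum y_n$ contradicts (\ref{cy}). This proves the
claim.

Now let $V, W$ and $x$ be as in Lemma \ref{angle}. Let
$f : [0,\infty) \to [0,1]$ be continuous, with $f = 1$ on $[0,1/4]$ and
$f = 0$ on $[1/2,\infty)$. Apply the claim to $V$, $V(x,[0,1/2])$ and $f(x)$,
and then to $W$, the tight field $V(x,[1/4,\infty))$, and $1 - f(x)$. For all
but finitely many $t$, for unit vectors $\xi \in V_t$ and $\zeta \in W_t$, and
for $\Vert \rho \Vert \leq 1$, we obtain
$$\Vert S f(x) \rho \Vert \leq c \Vert S \xi \Vert , \qquad
\Vert S (1 - f(x)) \rho \Vert \leq c \Vert S \zeta \Vert
= c \Vert S f(x) \zeta \Vert \leq c^2 \Vert S \xi \Vert .$$
So at such points, provided that $V_t \neq 0 \neq W_t$, the map $S_t$ is
continuous and $\Vert S_t \Vert \leq (c + c^2) \Vert S_t \xi \Vert$. Apply the
same conclusion to $\Phi^{-1}$, the fields $\Phi(V), \Phi(W)$, and the unit
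vector $S_t \xi / \Vert S_t \xi \Vert$. It gives
$\Vert S_t^{-1} \Vert \leq c' / \Vert S_t \xi \Vert$, again with finitely many
exceptions. Thus $\kappa$ is bounded on $\{ t : V_t \neq 0 \neq W_t \}$,
outside a finite set.

Finally, $\Omega(a,\epsilon)$ is covered by finitely many sets of this form,
coming from pairs $V(a,(-\infty,\lambda])$ and
$V(a,[\lambda + \epsilon/3,\infty))$. At least one field in each pair is
tight. Infinite dimensional exceptional points are covered by Lemma \ref{inf}.
\end{proof}

\begin{proposition} \label{lsc}
For each constant $c$, the set $\{ t \in T : \kappa(t) \leq c \}$ is closed.
\end{proposition}

\begin{proof}
Let $t$ be in the closure of this set, with $\dim H_t \geq 2$, and fix a unit
vector $\xi_0 \in H_t$. By \cite[Section 3.4]{Dix}, its state is the weak*
limit of the states given by a net of unit vectors $\xi_i \in H_{s_i}$, where
$\kappa(s_i) \leq c$. Normalize so that $\Vert S_{s_i}^{-1} \Vert = 1$. Form
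the ultraproducts ${\mathbf H}$, ${\mathbf K}$ and ${\mathbf S}$ of the
$H_{s_i}$, $K_{s_i}$ and $S_{s_i}$, along an ultrafilter refining the order
filter. Then ${\mathbf S}$ is linear or conjugate linear,
$\Vert {\mathbf S} \Vert \leq c$, and $\Vert {\mathbf S}^{-1} \Vert \leq 1$.
Let ${\mathbf H}_0$ and ${\mathbf K}_0$ be the null spaces of $A$ and $B$,
that is, the kernels of $k_A$ and $k_B$. By Lemma \ref{esc},
${\mathbf S} {\mathbf H}_0 = {\mathbf K}_0$. The formula
$j(a \xi_0) = (a \xi_i)$ defines an isometric $A$-module map
$j : H_t \to {\mathbf H}_0^\perp$. Let $P$ be the projection onto
${\mathbf K}_0^\perp$, and put $Q = P {\mathbf S} j$. Then
$$c \Vert \xi \Vert \geq \Vert Q \xi \Vert =
\dist({\mathbf S} j \xi, {\mathbf K}_0) \geq \dist(j \xi, {\mathbf H}_0)
= \Vert \xi \Vert , \qquad \xi \in H_t .$$

Fix $\xi \neq 0$, and a unit vector $\eta \in \varphi(\Cdb \xi)$. For
$e \in A_{sa}$ with $e \xi = \xi$, put $V^e = V(e,[1/2,\infty))$. We have
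$j \xi = f(e) j \xi$ for any continuous $f$ with $f(1) = 1$, so $j\xi$ can be
represented by vectors in $V^e$. Hence $L(\Phi(V^e))$ annihilates
${\mathbf S} j \xi$, and so also $Q \xi$. By transitivity
$\bigcap_e V^e = \Cdb \xi$. So the left ideals $L(\Phi(V^e))$ span a dense
subspace of $L(\Cdb \eta)$, and $L(\Cdb \eta)$ annihilates $Q \xi$. By
(\ref{dist}), $b \eta \mapsto b Q \xi$ is a bounded $B$-module map
$K_t \to {\mathbf K}_0^\perp$, and it takes $\eta$ to $Q\xi$.

Write the part of ${\mathbf K}$ on which $B$ acts as a multiple of $t$ in the
form $K_t \otimes M$. We have shown that $Q \xi = \eta \otimes \mu_\xi$ for
some nonzero $\mu_\xi \in M$. If $\xi$ and $\xi'$ are independent, then so are
$\eta$ and $\eta'$. As $Q \xi + Q \xi'$ is again an elementary tensor,
$\mu_\xi$ and $\mu_{\xi'}$ are proportional. Therefore
$Q \xi = S' \xi \otimes \mu$ for a fixed unit vector $\mu$. The map $S'$ is
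linear or conjugate linear, it induces $\varphi_t$, and
$\Vert \xi \Vert \leq \Vert S' \xi \Vert \leq c \Vert \xi \Vert$.
\end{proof}

Let $T_3 = \{ t : \dim H_t \geq 3 \}$ and $D = \{ t : \dim H_t = 2 \}$, and
put
$$F = D \cap \overline{T_3}, \qquad U = D \setminus F .$$
Then $U$ is open in $T$. It is the spectrum of the largest $2$-homogeneous
ideal of $A$, that is, the largest ideal whose irreducible representations are
all two-dimensional.

\begin{corollary} \label{onF}
The function $\kappa$ is bounded on $F \cap \Omega(a,\epsilon)$. In
particular, every point of $F$ is semilinear.
\end{corollary}

\begin{proof}
Put $\Omega = \Omega(a,\epsilon)$. There is a finite set $E \subset T_3$ of
closed points such that $\kappa$ is bounded on
$(T_3 \cap \Omega) \setminus E$. Since $\Omega$ is open, the closure of this
set contains $F \cap \Omega$. Now use Proposition \ref{lsc}.
\end{proof}

\section{FROM SIMILARITIES TO JORDAN ISOMORPHISMS}

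Suppose first that $\kappa$ is bounded on $T$. Normalize so that
$\Vert S_t^{-1} \Vert = 1$. Then $S = \bigoplus S_t$ is a bounded invertible
real linear operator from $H = \bigoplus H_t$ onto $K = \bigoplus K_t$. We
view $A$ and $B$ as acting on $H$ and $K$. Let $\cA$ be the closed real
$*$-algebra of elements of $A$ on which every character is real, and define
$\cB$ similarly. Thus $\cA = A$ if $A$ has no characters. The next lemma is a
similarity invariant form of the fact that $q$-continuous elements are
multipliers \cite{APT}.

\begin{lemma} \label{qc}
If $\kappa$ is bounded, then $\cB S \cA S^{-1} \subset \cB$ and
$\cA S^{-1} \cB S \subset \cA$.
\end{lemma}

\begin{proof}
Let $c = \Vert S \Vert$, $a \in A_{sa}$, $b \in {\rm Ball}(B)$ and
$\epsilon > 0$. Cover the spectrum of $a$ by consecutive intervals
$I_j = [\lambda_j, \lambda_j + \epsilon]$, $1 \leq j \leq n$. Put
$V^j = V(a,I_j)$ and $W^j = \Phi(V^j)$. Let ${\mathcal L}$ be the closure of
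the set of rows $(b' + l_1, \dots, b' + l_n)$, where $b' \in B$ and
$l_j \in L(W^j)$. The matrices with all rows in ${\mathcal L}$ form a closed
left ideal of $M_n(B)$. Its null field consists of the $(\eta_j) \in K_t^n$
with $\eta_j \in W^j_t$ and $\sum \eta_j = 0$. Take such a unit vector, and
put $\xi_j = S^{-1} \eta_j$. Since $V^i \perp V^j$ for $|i-j| \geq 2$,
$$\Big\Vert \sum \lambda_j \eta_j \Big\Vert =
\Big\Vert S \sum (\lambda_j - a) \xi_j \Big\Vert \leq \sqrt{2} \, c \epsilon .$$
By (\ref{dist}) there are $b'$ and $l_j$ as above such that the row
$(\lambda_j b - b' - l_j)_j$ has norm at most $2 c \epsilon$. Write a unit
vector $\xi \in H_t$ as an orthogonal sum $\sum \xi_j$, with
$\xi_j \in V^j_t$, and apply this row to $(S \xi_j)$. This gives
$\Vert b S \sum \lambda_j \xi_j - b' S \xi \Vert \leq 2 c^2 \epsilon$. Also
$\Vert a \xi - \sum \lambda_j \xi_j \Vert \leq \epsilon$. Hence
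$\Vert b S a S^{-1} - b' \Vert \leq 3 c^2 \epsilon$, and so
$b S a S^{-1} \in B$.

It follows that $B S a S^{-1} \subset B$ for all $a$ in the closed real
algebra $\cA_0$ generated by $A_{sa}$. If $z$ is a commutator of selfadjoint
elements, then $z$ and $iz$ lie in $\cA_0$, so that $AzA \subset \cA_0$. Thus
$\cA_0$ contains the closed commutator ideal $I$, and
$\cA_0 = A_{sa} + I = \cA$. Evaluating at the characters gives the first
inclusion. The second follows by symmetry.
\end{proof}

If $A$ and $B$ are unital, the lemma says that $S \cA S^{-1} = \cB$. In
general this is false (see Remark 1 in Section 6). Instead we shall obtain a
nonselfadjoint Morita equivalence, and make it selfadjoint. If $w$ is
injective with dense range, its {\em polar part} is the surjective isometry
$v$ with $w = v |w|$. We say that an invertible $w$ {\em normalizes} $\cB$ if
$w \cB w^{-1} = \cB$. The following goes back to Gardner \cite{Gar}.

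\begin{lemma} \label{gard}
If a positive invertible real linear operator $h$ on $K$ normalizes $\cB$,
then so does $h^{1/2}$. If an invertible $w$ normalizes $\cB$, then so does
its polar part.
\end{lemma}

\begin{proof}
After complexifying, ${\rm Ad}\, h = \exp({\rm ad} \log h)$, and
${\rm ad} \log h$ has real spectrum. So ${\rm Ad}\, h^{\pm 1/2}$ are the
principal powers $({\rm Ad}\, h)^{\pm 1/2}$. By the binomial series about a
large positive number, they are norm limits of real polynomials in
${\rm Ad}\, h$, and so they preserve $\cB$. For the second statement, note
that $w^*$ normalizes $\cB$, and hence so do $w^* w$ and $|w|$.
\end{proof}

\begin{proposition} \label{unit}
If $\kappa$ is bounded, and $u$ is the polar part of $k_B S$, then
$u A_{sa} u^* = B_{sa}$.
\end{proposition}

\begin{proof}
Put $X = \cB S$ and $Y = \cA S^{-1}$. By Lemma \ref{qc}, $X$ is a
$\cB$-$\cA$-bimodule, $Y$ is an $\cA$-$\cB$-bimodule, $XY \subset \cB$ and
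$YX \subset \cA$. Let $(f_m)$ be a positive contractive approximate identity
for $A$. The closed left ideal $B S \cA S^{-1}$ has null field $0$, so it
equals $B$. Consequently
\begin{equation} \label{nd}
b S f_m S^{-1} \to b , \qquad b \in B .
\end{equation}
From this and its symmetric version, $X \cA = X$, $Y \cB = Y$, $XY = \cB$ and
$YX = \cA$. So $Z = XX^*$ and $Z' = Y^* Y$ are selfadjoint nondegenerate
$\cB$-bimodules, and $ZZ' = X (YX)^* Y = \cB = Z'Z$.

{\em Step 1: there is a positive invertible $g$ with $Z = g \cB = \cB g$.} We
use a `quasi-unit' as in \cite{BMP}. Choose $d_n \in B_+$ with
$\sum d_n^2 = 1$ strictly. Put $x_n = d_n S \in X$ and
$y_n = f_{m(n)} S^{-1} d_n \in Y$, where by (\ref{nd}) we arrange that
$\Vert x_n y_n - d_n^2 \Vert \leq 2^{-n-1}$. The sums $g = \sum x_n x_n^*$ and
$g' = \sum y_n^* y_n$ converge strongly, and $1 \leq g \leq \Vert S \Vert^2$
and $g' \leq 1$. Since $\Vert \sum x_n y_n - 1 \Vert \leq 1/2$, the
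Cauchy--Schwarz inequality shows that $g'$ is invertible. For $b \in \cB$ we
have
$$\Big\Vert \sum_{n > N} x_n x_n^* b \Big\Vert \leq \Vert S \Vert^2 \,
\Big\Vert \sum_{n > N} b^* d_n^2 b \Big\Vert^{1/2} \to 0 .$$
So $g \cB \subset Z$, and by taking adjoints $\cB g \subset Z$. Similarly
$g' \cB$ and $\cB g'$ lie in $Z'$. Hence $g g' \cB \subset ZZ' = \cB$ and
$g' g \cB \subset \cB$, so that $gg'$ belongs to the idealizer of $\cB$. This
is a norm closed unital $*$-algebra, and so it contains $(gg')^{-1}$.
Therefore $g^{-1} \cB = g' (gg')^{-1} \cB \subset Z'$, and
$\cB g^{-1} \subset Z'$. Thus $g^{-1} Z$ and $Z g^{-1}$ lie in $\cB$, which
completes Step 1. By Lemma \ref{gard}, $g^{1/2}$ normalizes $\cB$.

{\em Step 2: a first isomorphism.} Put $X_1 = g^{-1/2} X$ and
$Y_1 = Y g^{1/2}$. Then $X_1 X_1^* = \cB$, $Y_1 X_1 = \cA$ and
$Y_1 \cB = Y_1$. Hence $X_1^* = \cA X_1^* = Y_1 X_1 X_1^* = Y_1$, and so
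$X_1^* X_1 = \cA$. We now use a polar decomposition, as in \cite{Br}. Let
$w_1 = g^{-1/2} k_B S \in X_1$, and write $w_1 = p u_1$, where
$p = (w_1 w_1^*)^{1/2} \in \cB$ and $u_1$ is the polar part. The element
$k_1 = g^{-1/2} k_B g^{1/2}$ of $\cB$ satisfies $k_1 \cB = \cB$, and $p^2$
dominates a positive multiple of $k_1 k_1^*$. So $p$ is strictly positive.
Also $\cB w_1 = g^{-1/2} \cB k_B S = X_1$. Therefore
$X_1 = \cB p u_1 = \cB u_1$, and $\cA = X_1^* X_1 = u_1^* \cB u_1$.

{\em Step 3: removing the dependence on $g$.} Since $k_B S = g^{1/2} p u_1$,
we have $u = v u_1$, where $v$ is the polar part of $w = g^{1/2} p$. It
remains to show that $v$ normalizes $\cB$. For $\epsilon > 0$ the polar part
$v_\epsilon$ of $w_\epsilon = g^{1/2} (p + \epsilon)$ does so, by Lemma
\ref{gard}. As $\epsilon \to 0$ we have $w_\epsilon \to w$,
$|w_\epsilon| \to |w|$ and $|w_\epsilon^*| \to |w^*|$ in norm. It follows that
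$(v_\epsilon - v) |w| \to 0$ and $(v_\epsilon^* - v^*) w \to 0$. Now
$|w|^2 \geq p^2$, $p \cB = \cB$, and $w \cB = \cB g^{1/2}$. Hence
$v_\epsilon b \to v b$ and $v_\epsilon^* b \to v^* b$ in norm, for all
$b \in \cB$. Applying this to products $b_1 b_2^*$ gives
$v \cB v^* \subset \cB$ and $v^* \cB v \subset \cB$. Thus $u \cA u^* = \cB$,
and we take selfadjoint parts.
\end{proof}

The point of Step 3 is that $u$ is computed separately at each $t$. This
allows us to patch, and so to drop the assumption that $\kappa$ is bounded.

\begin{lemma} \label{glue}
Let $C_1, \dots, C_n$ be closed sets covering $T$, and let $y = (y_t)$ with
$y_t \in B(K_t)$. If there are $b_j \in B$ with
$\Vert y_t - (b_j)_t \Vert \leq \epsilon$ for $t \in C_j$, then
$\dist(y,B) \leq 3 \epsilon$.
\end{lemma}

\begin{proof}
Let $z_j \in B^{**}$ be the central projection with
$z_j B^{**} = (B_{C_j})^{**}$. Then $z_i z_j$ corresponds to $C_i \cap C_j$,
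so $\Vert (b_i - b_j) z_i z_j \Vert \leq 2 \epsilon$. Hence
$b'' = \sum_j b_j z_j \prod_{i < j} (1 - z_i)$ satisfies
$\Vert (b'' - b_j) z_j \Vert \leq 2 \epsilon$ for all $j$. Passing to second
duals does not change the distance from a point to a subspace. So in
$\bigoplus_j B_{C_j}$ the distance from $(b_j)$ to the image of $B$ is at most
$2 \epsilon$.
\end{proof}

\begin{theorem} \label{lin}
If every point of $D$ is semilinear, then $A$ and $B$ are Jordan
$*$-isomorphic.
\end{theorem}

\begin{proof}
If $\kappa(t) < \infty$, let $u_t$ be the polar part of $(k_B)_t S_t$.
Otherwise $H_t$ is finite dimensional, and we let $u_t : H_t \to K_t$ be any
unitary. For $a \in A_{sa}$ put $\alpha(a) = (u_t a_t u_t^*)_t$. This does not
depend on the normalization of the $S_t$.

Fix $\epsilon > 0$. By Proposition \ref{bdd}, $\kappa$ is bounded on
$\Omega(a,\epsilon) \setminus E$, where $E$ is a finite set of finite
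dimensional points. By Proposition \ref{lsc} it is bounded on the closure $C$
of this set. Proposition \ref{unit}, applied to $A_C$ and $B_C$, shows that
$\alpha(a)$ agrees on $C$ with an element of $B$. The same is trivially true
on each closed set $\{ t \}$ with $t \in E$. The rest of $T$ is covered by
finitely many of the closed sets
$$G_j = \{ t : {\rm Sp}(a_t) \subset [j \epsilon, (j+2) \epsilon] \},
\qquad j \in {\mathbb Z} .$$
If this interval contains $0$, then $\alpha(a)$ is within $2\epsilon$ of $0$
on $G_j$. If not, the field of all vectors over $G_j$ is tight for $A$, and
hence for $B$. Then $B_{G_j}$ is unital, and $\alpha(a)$ is within
$2 \epsilon$ of $j \epsilon 1$ on $G_j$. By Lemma \ref{glue},
$\dist(\alpha(a),B) \leq 6 \epsilon$. Thus $\alpha(A_{sa}) \subset B_{sa}$.

Since Proposition \ref{unit} gives an equality, the same argument shows that
$(u_t^* b_t u_t)_t \in A$ for $b \in B_{sa}$. So $\alpha$ is a real linear
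bijection $A_{sa} \to B_{sa}$ preserving squares. Its complexification is a
Jordan $*$-isomorphism.
\end{proof}

\section{TWO-DIMENSIONAL REPRESENTATIONS}

By Corollary \ref{onF}, the hypothesis of Theorem \ref{lin} can fail only on
$U$. We now suppose that $A$ and $B$ are separable, and alter $\Phi$ there.
The space $D$ is locally compact and second countable, and the $B(H_t)$, for
$t \in D$, form a locally trivial bundle in which the elements of $A$ are
continuous sections \cite[3.6.4, Section 10.5]{Dix}. So the lines over $D$,
topologized as pure states, form a locally trivial bundle $P_A$ of
$2$-spheres. Define $P_B$ similarly. A {\em M\"obius map} between fibres is
one induced by a linear or conjugate linear bijection.

Call a sequence of distinct points $t_n \in D$ {\em settled} if orthonormal
bases have been chosen in the $H_{t_n}$ and $K_{t_n}$ so that $a_{t_n}$ and
$b_{t_n}$ converge for all $a \in A$ and $b \in B$. Every sequence of distinct
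points has a settled subsequence. The limits define $*$-homomorphisms $\pi_A$
and $\pi_B$ into $M_2$. There are two cases. Either $t_n$ converges in $D$ to
a point $t$, which is the class of both $\pi_A$ and $\pi_B$, and we discard a
term equal to $t$. Or $t_n$ leaves every compact subset of $D$, and each of
$\pi_A$, $\pi_B$ is a sum of two maps which are characters or $0$. For a line
$\ell \subset \Cdb^2$, let $\Lambda_A(\ell)$ be the null field of
$\{ a : \pi_A(a) \ell = 0 \}$. Define $\Lambda_B$ similarly.

\begin{lemma} \label{lim}
Let $(t_n)$ be settled, and let $\ell_n$ be lines in $H_{t_n}$. If
$\ell_n \to \ell$ and $\varphi(\ell_n) \to m$ in the chosen coordinates, then
$\Lim \ell_n = \Lambda_A(\ell)$ and $\Lambda_B(m) = \Phi(\Lambda_A(\ell))$.
\end{lemma}

\begin{proof}
The $t_n$ restrict to inequivalent irreducible representations of
$\ker \pi_A$. So $a \mapsto (a_{t_n})$ maps $\ker \pi_A$ onto $c_0(M_2)$. If
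$\pi_A(a) \ell = 0$, then the norm of $a$ on $\ell_n$ tends to $0$. Hence for
large $N$ an arbitrarily small element of $\ker \pi_A$ agrees with $a$ on all
$\ell_n$ with $n \geq N$. Thus $\bigcup L_N$ is dense in
$\{ a : \pi_A(a) \ell = 0 \}$, which gives the first assertion. The second
follows by applying the first to $B$ too.
\end{proof}

\begin{proposition} \label{two}
If $A$ and $B$ are separable, then there is an isomorphism $\Phi'$ between
their lattices of closed fields for which every point of $D$ is semilinear.
\end{proposition}

\begin{proof}
{\em Step 1: continuity.} Suppose that $\ell_n \to \ell$ in $P_A$, where
$\ell_n$ lies over $t_n$ and $\ell$ lies over a nonisolated point $t$ of $D$.
If the $t_n$ are distinct, then $\varphi(\ell_n) \to \varphi(\ell)$ by Lemma
\ref{lim}. If $t_n = t$ for all $n$, the same follows by approximating each
$\ell_n$ from other fibres and taking a diagonal sequence. So $\varphi$ is
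continuous at $\ell$. Let $D'$ be the union of $F$ and the nonisolated points
of $D$. This is closed in $D$, and $(\varphi_t)_{t \in D'}$ is a continuous
family of homeomorphisms of spheres.

{\em Step 2: poles.} The traceless selfadjoint operators on $H_t$ form a
Euclidean $3$-space, whose unit sphere we identify with the fibre of $P_A$.
Let $(a_j)$ be dense in the unit ball of $A_{sa}$, let $v_j(t)$ be the
traceless part of $(a_j)_t$, and put
$$q_t = \sum_j 2^{-j} \, v_j(t) \otimes v_j(t) .$$
This is a continuous family of positive operators on these $3$-spaces, with
eigenvalues $\lambda_1 \geq \lambda_2 \geq \lambda_3 > 0$. Where
$\lambda_1 > \lambda_2$, the top eigenspace meets the sphere in a pair of
orthogonal lines depending continuously on $t$. We call them the {\em poles}.
Let $N$ be the closed set where $\lambda_1 \geq 2 \lambda_2$. For
$\lambda > 0$, the set where $\lambda_1 \geq \lambda$ is covered by finitely
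many sets $\Omega(a_j,\epsilon)$. So by Corollary \ref{onF} there is a
continuous $\beta : (0,\infty) \to [0,\infty)$ with
$\log \kappa \leq \beta(\lambda_1)$ on $F$.

{\em Step 3: straightening.} We construct a continuous family
$(\varphi'_t)_{t \in D}$ of M\"obius maps such that
\begin{itemize}
\item[(a)] $\varphi'_t = \varphi_t$ for $t \in F$;
\item[(b)] $\varphi'_t$ and $\varphi_t$ agree on the poles, for $t \in N$.
\end{itemize}
Let $G$ be the group of orientation preserving homeomorphisms of the Riemann
sphere which fix $0, 1$ and $\infty$. By Kneser's theorem \cite{Kn,Fr}, the
group of all orientation preserving homeomorphisms strongly deformation
retracts onto $SO(3)$. It also retracts onto $G$, by composing with the
M\"obius map which restores $0,1,\infty$, and this retraction is constant on
$SO(3)$. So there is a homotopy $h_s : G \to G$ with $h_0 = {\rm id}$,
$h_1 \equiv 1$, and $h_s(1) = 1$ for all $s$.

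Choose a locally finite sequence of open sets $O_i \subset D'$, and continuous
$\psi_i : D' \to [0,1]$ with compact support in $O_i$, such that the sets
$\{ \psi_i = 1 \}$ cover $D'$. We may assume that $P_A$ has three disjoint
continuous sections over $O_i$, which include the poles at all points of
$O_i \cap N$. Starting with $f_t = \varphi_t$, we make the following change
over $O_1, O_2, \dots$ in turn. Let $m_t$ be the orientation preserving
M\"obius map taking $0,1,\infty$ to the three sections. There is a unique
M\"obius map $m'_t$ with $g_t = (m'_t)^{-1} f_t m_t \in G$, and it depends
continuously on $t$. Replace $f_t$ by $m'_t \, h_{\psi_i(t)}(g_t) \, m_t^{-1}$.
This does not change the values on the three sections, and it does not change
$f_t$ if $f_t$ is already M\"obius. The new map is M\"obius where
$\psi_i = 1$. The process is locally finite, and yields $\varphi'$ over $D'$.

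The remaining points $t$ are isolated. Let ${\mathcal M}_t$ be the nonempty
set of M\"obius maps at $t$ allowed by (b). If $D'$ is empty, choose
$\varphi'_t \in {\mathcal M}_t$ arbitrarily. Otherwise fix metrics on $D$ and
on the bundle of M\"obius maps, and choose $t' \in D'$ with
$d(t,t') \leq 2 d(t,D')$. Then choose $\varphi'_t \in {\mathcal M}_t$ whose
distance to $\varphi'_{t'}$ is within $d(t,D')$ of the infimum. If such points
$t_n$ converge to $t_0 \in D'$, then by Step 1 the map $\varphi'_{t_0}$ is a
limit of maps in ${\mathcal M}_{t_n}$. Hence
$\varphi'_{t_n} \to \varphi'_{t_0}$, as required.

{\em Step 4: normalizing.} For $t \in N$, let $\xi_1, \xi_2$ be unit vectors
in the poles, let $S'$ induce $\varphi'_t$, and put
$r = \log (\Vert S' \xi_1 \Vert / \Vert S' \xi_2 \Vert)$. Let $r_0$ be the
nearest point to $r$ in $[-\beta(\lambda_1), \beta(\lambda_1)]$. Take a
continuous $\psi : D \to [0,1]$ which is $1$ where
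$\lambda_1 \geq 3 \lambda_2$ and $0$ where $\lambda_1 \leq 2 \lambda_2$.
Precompose $S'$ with the linear map
$\xi_1 \mapsto e^{\psi(t) (r_0 - r)} \xi_1$, $\xi_2 \mapsto \xi_2$. The
resulting M\"obius map does not depend on the order of the poles. Continuity,
(a) and (b) are preserved, and now also
\begin{itemize}
\item[(c)] $|r| \leq \beta(\lambda_1)$ wherever $\lambda_1 \geq 3 \lambda_2$.
\end{itemize}

{\em Step 5: limits.} Let $(t_n)$ be a settled sequence in $U$ which leaves
every compact subset of $U$. We claim that if $\ell_n \to \ell$ and
$\varphi'(\ell_n) \to m$, in the chosen coordinates, then
\begin{equation} \label{same}
\Lambda_B(m) = \Phi(\Lambda_A(\ell)) .
\end{equation}
If $t_n$ converges in $D$, its limit lies in $F$, and (\ref{same}) follows
from (a) and continuity. Otherwise $\pi_A = \chi_1 \oplus \chi_2$, and the
values of $\Lambda_A$ and $\Lambda_B$ may be viewed as sets of characters,
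that is, as subsets of $T$. Passing to subsequences in Lemma \ref{lim}, for
$\varphi$ and $\varphi^{-1}$, shows that $\Lambda_A$ and $\Lambda_B$ have the
same range. If $\chi_1 = \chi_2$ this range has one element, and (\ref{same})
is clear.

Suppose then that $\chi_1 \neq \chi_2$, and let $p_1, p_2$ be the coordinate
lines. We have $\Lambda_A(p_i) = \{ \chi_i \} \setminus \{ 0 \}$, and
$\Lambda_A$ takes the value $\{ \chi_1, \chi_2 \} \setminus \{ 0 \}$ at all
other lines. The range determines the unordered pair $\chi_1, \chi_2$. So
after a change of basis for $B$ we have $\Lambda_A = \Lambda_B = \Lambda$. The
operators $q_{t_n}$ converge to a nonzero operator of rank one. Hence (c)
applies for large $n$, with $\beta(\lambda_1)$ bounded, and the poles converge
to $p_1, p_2$. Pass to a subsequence along which their images under $\varphi$
converge, to $p_1', p_2'$ say. By Lemma \ref{lim},
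$\Lambda(p_i') = \Lambda(p_i)$, and in particular $p_1' \neq p_2'$. By (b) and
(c), a subsequence of $\varphi'_{t_n}$ converges to a M\"obius map $M$ with
$M p_i = p_i'$. If $\Lambda(p_i)$ differs from
$\{ \chi_1, \chi_2 \} \setminus \{ 0 \}$, then $\Lambda$ takes this value only
at $p_i$, so $M p_i = p_i$. Thus $\Lambda \circ M = \Lambda$. Since
$m = M \ell$, this proves (\ref{same}).

{\em Step 6: closed fields.} Put $\varphi' = \varphi$ off $D$. Let $V$ be a
closed field of $A$, and let $V'$ be the field whose lines are the images
under $\varphi'$ of the lines in $V$. Then $V' = \Phi(V)$ off $U$. We show
that $V'$ is closed. Let $J$ be the ideal of $B$ with spectrum $U$.

The lines in $V'$ over $U$ form a closed subset of $P_B|_U$, since $\varphi'$
is a homeomorphism. Let $t \in U$. If $V'_t = 0$, then $V'$ vanishes near $t$.
If $V'_t$ is a line, then near $t$ the field $V'$ is a continuous family of
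lines over a closed set, and is $0$ elsewhere. In either case Tietze's theorem
and a cutoff give an element of $J \cap L(V')$ whose kernel at $t$ is $V'_t$.
So $V'|_U$ is a closed field for $J$.

Now let $b \in L(\Phi(V))$. We claim that the norm of $b$ on $V'_t$ tends to
$0$ at infinity in $U$. If not, there are $t_n$, $\ell_n \subset V$, $\ell$
and $m$ as in Step 5, with $\pi_B(b) m \neq 0$. But
$\Lambda_A(\ell) = \Lim \ell_n \subset V$. So (\ref{same}) gives
$\Lambda_B(m) \subset \Phi(V)$, whence $\pi_B(b) m = 0$. This proves the
claim. If $(e_n)$ is an approximate identity for $C_0(U)$, it follows from
(\ref{dist}) that $(e_n b)$ is Cauchy in $J/(J \cap L(V'))$. Its limit is
represented by some $x \in J$ which agrees with $b$ on $V'|_U$. Then
$b - x \in L(V')$, and $b - x$ agrees with $b$ off $U$. Hence the null field
of $L(V')$ equals $V'$ off $U$, as well as on $U$.

The same argument applies to $(\varphi')^{-1}$, since (\ref{same}) is
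symmetric. So $\Phi'(V) = V'$ defines the required isomorphism.
\end{proof}

\begin{theorem} \label{main}
Let $A$ and $B$ be $C^*$-algebras. Suppose either that both are separable, or
that both are $\sigma$-unital and $A$ has no nonzero $2$-homogeneous ideal.
The following are equivalent:
\begin{itemize}
\item [(i)] The lattices $\cH(A)$ and $\cH(B)$ are isomorphic.
\item [(ii)] $A$ and $B$ are Jordan $*$-isomorphic.
\item [(iii)] $A$ and $B$ are isometrically isomorphic as Banach spaces.
\end{itemize}
If $A$ is prime, in particular if $A$ is simple, then these hold iff $A$ is
$*$-isomorphic to $B$ or to $B^{\rm op}$.
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (ii) \ In the separable case use Proposition \ref{two} and
Theorem \ref{lin}. In the other case $U$ is empty, and we use Corollary
\ref{onF} and Theorem \ref{lin}.

We saw in the introduction that (ii) implies (i). The equivalence of (ii) and
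(iii) is Kadison's theorem on isometries \cite{Kad,PS}. The last statement
follows from Herstein's theorem \cite{Her} that a Jordan isomorphism onto a
prime algebra is multiplicative or antimultiplicative.
\end{proof}

\section{APPLICATIONS AND REMARKS}

For most unital algebras the proof identifies every lattice isomorphism.

\begin{corollary} \label{ftpg}
Let $A$ and $B$ be unital $C^*$-algebras. Suppose that $A$ has no characters,
no nonzero $2$-homogeneous ideal, and no nonzero finite dimensional direct
summand. Then the isomorphisms between their lattices of closed left ideals
are exactly the maps $L \mapsto \theta(L)$, where $\theta : A \to B$ is a
bounded real linear algebra isomorphism. Moreover $\theta$ is unique.
\end{corollary}

\begin{proof}
Clearly each $\theta$ gives a lattice isomorphism. Conversely, given $\Phi$,
every point of $T$ is semilinear, and the compact space $T$ is covered by
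finitely many sets $\Omega(a,\epsilon)$. By Propositions \ref{bdd} and
\ref{lsc}, $\kappa$ is bounded on a closed set whose complement consists of
finitely many finite dimensional points. This complement is clopen, so it is
empty by hypothesis. By Lemma \ref{qc}, $\theta(a) = S a S^{-1}$ maps $A$ onto
$B$, and $\theta(L(V)) = L(\Phi(V))$.

For uniqueness, suppose that an automorphism $\theta$ of $A$ fixes every
closed left ideal, and let $0 \neq \xi \in H_t$. Then
$R(a \xi) = \theta(a) \xi$ is a well defined additive bijection of $H_t$, with
$R a_t = \theta(a)_t R$. So
$L(\Cdb R \zeta) = \theta(L(\Cdb \zeta)) = L(\Cdb \zeta)$ for all $\zeta$. An
additive map preserving each line in a space of dimension at least two is a
scalar. Hence $\theta(a)_t = a_t$.
\end{proof}

The closed submodules of a right $C^*$-module $Z$ are its right $M$-ideals
(see \cite[Section 5]{BHN}). They correspond bijectively to the HSA's of the
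algebra $\Kdb(Z)$ of `compact' operators on $Z$. We therefore have a
fundamental theorem of projective geometry for $C^*$-modules.

\begin{corollary} \label{mod}
Two separable $C^*$-modules $Z$ and $Z'$, over any $C^*$-algebras, have
isomorphic lattices of closed submodules iff $\Kdb(Z)$ and $\Kdb(Z')$ are
Jordan $*$-isomorphic. In particular, if $A$ and $B$ are separable and simple,
then the standard modules $\ell^2(A)$ and $\ell^2(B)$ have isomorphic lattices
of closed submodules iff $A$ is strongly Morita equivalent to $B$ or to
$B^{\rm op}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $\Kdb(Z)$ and $\Kdb(Z')$. For the second statement
use the fact that $\Kdb(\ell^2(A))$ is the stabilization of $A$, and that
separable $C^*$-algebras are strongly Morita equivalent iff they are stably
isomorphic \cite{BGR}.
\end{proof}

{\bf Example.} Theorem \ref{main} fails without a countability hypothesis,
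even if all irreducible representations are infinite dimensional. We use
$C^*$-modules which are boundedly but not unitarily isomorphic, a phenomenon
studied by Brown \cite{Br}. Let $H$ be a nonseparable Hilbert space. Let $X$
be the set of operators $h$ on $H$ with $1/2 \leq h \leq 3/2$, which is
compact in the weak operator topology. Let $Z = C(X,H)$ be the $C(X)$-module
of norm continuous functions, with its usual inner product. Let $Z'$ be the
same module with the inner product $h \mapsto \langle f(h), h f'(h) \rangle$.
The two norms are equivalent, so $\cH(\Kdb(Z)) \cong \cH(\Kdb(Z'))$.

A Jordan $*$-isomorphism between $\Kdb(Z)$ and $\Kdb(Z')$ would preserve
orthogonality and $\sigma$-unitality of HSA's, and hence orthogonality and
countable generation of submodules. Every countably generated submodule lies
in some $C(X,H_1)$ with $H_1$ separable, and in $Z$ the latter is countably
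generated and orthogonally complemented. We show that $Z'$ has no such
property. Let $H_0 \subset H$ have orthonormal basis $(\eta_n)_{n \geq 1}$.
Suppose that $G$ is orthogonally complemented in $Z'$, and that
$C(X,H_0) \subset G \subset C(X,H_1)$ with $H_1$ separable. Take a unit vector
$\xi \perp H_1$, and let $f$ be the projection onto $G$ of the constant
function $\xi$. At $h = 1$ we have
$\Vert f(1) \Vert^2 = \langle f(1), \xi \rangle = 0$. The operators
$h_n = 1 + \frac{1}{2} (\xi \otimes \eta_n^* + \eta_n \otimes \xi^*)$ converge
to $1$ in $X$, so $f(h_n) \to 0$. But
$\langle \eta_n, h_n f(h_n) \rangle = \langle \eta_n, h_n \xi \rangle = 1/2$,
a contradiction. Thus $\Kdb(Z)$ and $\Kdb(Z')$ are not Jordan $*$-isomorphic.

\medskip

{\bf Remarks.} 1) Corollary \ref{ftpg} does not extend to nonunital algebras.
Let $A$ be the algebra of convergent sequences of compact operators on
$\ell^2$, and let $S_n = 1 + e_{n+1,1}$, with $S_\infty = 1$. Then
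$A S = A = A S^{-1}$, so $L \mapsto L S^{-1}$ is an automorphism of the
lattice of closed left ideals. However
$S_n e_{11} S_n^{-1} = e_{11} + e_{n+1,1}$ does not converge, so
$S A S^{-1} \neq A$.

2) Separability was used only in Section 5. We have not decided whether
Theorem \ref{main} holds for nonseparable $\sigma$-unital algebras which
contain a nonzero $2$-homogeneous ideal.

\end{document}
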